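\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\res}{\mathcal{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Mass concentration at the log-log scale]{Ground state mass concentration at the log-log scale for the $L^2$-critical nonlinear Schr\"odinger equation without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of the focusing cubic nonlinear Schr\"odinger equation on $\R^2$ that blow up at a finite time $T^*$. Without symmetry, they are known to concentrate the mass of the ground state in windows of width $o(\sqrt{T^*-t})$. We prove that every such solution, with arbitrary $L^2$ data, concentrates this mass along a sequence of times in any window asymptotically wider than $\big((T^*-t)/\log|\log(T^*-t)|\big)^{1/2}$. This scale is optimal. It had been reached only for radial solutions, or for solutions with mass close to that of the ground state. The main tool is a convexity inequality for a small power of the mass contained in a half-plane.
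\end{abstract}

\maketitle

\section{Introduction}

This article is about the size of the region into which mass collapses when a solution of
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u+|u|^2u=0,\\
u(0,x)=u_0(x),\qquad x\in\R^2,
\end{cases}
\end{equation}
develops a singularity. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the equation and the $L^2$ norm. Each $u_0\in L^2$ generates a solution on a maximal forward interval $[0,T^*)$, with finite $L^4_{t,x}$ norm on compact subintervals \cite{CW}. If $T^*<\infty$, the $L^4_{t,x}$ norm on $[0,T^*)$ is infinite, and we call $u$ a \emph{blowup solution}. The flow conserves the mass and, in $H^1$, the energy:
\[
M[u]=\|u\|_{L^2}^2,\qquad E[u]=\tfrac12\|\nabla u\|_{L^2}^2-\tfrac14\|u\|_{L^4}^4 .
\]
The ground state $Q$ is the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$.

Concentration of the mass $M[Q]$ for $H^1$ blowup solutions goes back to Merle and Tsutsumi \cite{MT}. For $L^2$ data, Bourgain \cite{B} found a positive amount of mass in windows of the parabolic width $(T^*-t)^{1/2}$. Colliander, Raynor, Sulem and Wright \cite{CRSW} obtained the full mass $M[Q]$ below the energy space. Their theorem concerns radial data in $H^s$ with $s>(1+\sqrt{11})/5$, and windows slightly wider than $(T^*-t)^{s/2}$. Hmidi and Keraani \cite{HK} removed the symmetry assumption. The work of Keraani \cite{K}, Killip, Tao and Visan \cite{KTV}, and Dodson \cite{D} then gave the mass $M[Q]$ for all $L^2$ data, in windows slightly wider than parabolic.

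The parabolic scale is not the true one. For $H^1$ solutions with mass just above $M[Q]$, Merle and Rapha\"el \cite{MR1,MR2} showed that the slowest collapse takes place at the scale
\[
\ell(t)=\left(\frac{T^*-t}{\log|\log(T^*-t)|}\right)^{1/2}.
\]
The strongest results we know for arbitrary mass are those of Kwak and Kwon \cite{KK}. They prove that every $L^2$ blowup solution concentrates the mass $M[Q]$, along a sequence of times, in windows of width $\ep(T^*-t)^{1/2}$ for every $\ep>0$. For \emph{radial} solutions they reach the scale $\ell(t)$. In another direction, Zhang \cite{Z} describes the limit of $|u(t)|^2\,dx$ for every $H^1$ blowup solution.

We reach the scale $\ell(t)$ with no assumption on symmetry, regularity or size.

\begin{theorem}\label{main}
For all $M,\ep>0$ there is $r=r(M,\ep)$ such that every blowup solution of \eqref{nls} with $u_0\in L^2$ and $M[u_0]\le M$ satisfies
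\begin{equation}\label{quant}
\limsup_{t\uparrow T^*}\ \sup_{y\in\R^2}\int_{|x-y|<r\ell(t)}|u(t,x)|^2\,dx\ \ge\ M[Q]-\ep .
\end{equation}
In particular, if $\gamma(z)\to\infty$ as $z\downarrow0$, however slowly, then
\begin{equation}\label{gammaform}
\limsup_{t\uparrow T^*}\ \sup_{y\in\R^2}\|u(t)\|_{L^2(|x-y|<\gamma(T^*-t)\ell(t))}\ \ge\ \|Q\|_{L^2}.
\end{equation}
For radial $u_0$ one may take $y=0$.
\end{theorem}

In the energy space we can also say how often the log-log rate is attained.

\begin{theorem}\label{H1thm}
There is an absolute constant $c_0>0$ such that every blowup solution with $u_0\in H^1$ satisfies, for all sufficiently small $\tau>0$,
\[
\sup_{\tau^2\le T^*-t\le\tau}\ \ell(t)\,\|\nabla u(t)\|_{L^2}\ge c_0 .
\]
\end{theorem}

The idea is to measure the width of a collapsing core by $\int m(t,x_1)^{\al}\,dx_1$, suitably truncated, where $m(t,x_1)$ is the mass to the right of the line with abscissa $x_1$. For small $\al$ this quantity is sensitive to tails of mass $e^{-1/\al}$. It obeys a second order differential inequality that forces a slowly collapsing core to have such a tail. On the other hand, among $B$ dyadic annuli around the core, some contain very little mass. The two facts conflict when $1/\al$ is a small multiple of $\log B$. Taking $B\sim|\log(T^*-t)|$ produces the double logarithm. To treat $L^2$ data we replace $u$ by a smooth approximate solution whose energy is negligible.

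Section \ref{sec:conc} deduces both theorems from Propositions \ref{key} and \ref{rigid}. Section \ref{sec:local} constructs the approximate solution. The convexity inequality and Proposition \ref{rigid} are proved in Section \ref{sec:convex}, and Proposition \ref{key} is proved in Section \ref{sec:last}.

\begin{remark}
The scale $\ell(t)$ is optimal. For any ball $\mathcal B$ of radius $\varrho$,
\begin{equation}\label{ball}
\|f\|_{L^2(\mathcal B)}^2\lesssim\varrho\|f\|_{L^4}^2\lesssim\varrho\|f\|_{L^2}\|\nabla f\|_{L^2}.
\end{equation}
The blowup solutions of \cite{MR1} satisfy $\|\nabla u(t)\|_{L^2}\lesssim1/\ell(t)$, so their mass in any window of width $o(\ell(t))$ tends to zero. That result uses a spectral property, whose proof in two dimensions is numerically assisted \cite{FMR}. Our proofs do not use it.
\end{remark}

\begin{remark}
As in \cite{CRSW} and \cite{KK}, concentration is obtained along a sequence of times. We do not know whether the $\limsup$ in \eqref{gammaform} can be replaced by a $\liminf$. For radial solutions, \cite{KK} gives more than Theorem \ref{main}: it covers all dimensions $d\ge2$, controls the whole core on average in time, and has a sharp constant. What is new here is the nonradial case, which we treat only in two dimensions.
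\end{remark}

\begin{remark}
The functional in Section \ref{sec:convex} has the form $\int G(m)\,dx_1$ with $G$ concave. For quadratic $G$ it is the bilinear virial functional of Planchon and Vega \cite{PV}. Convexity as a route to lower bounds on Schr\"odinger waves is familiar from Escauriaza, Kenig, Ponce and Vega \cite{EKPV}, and unique continuation was brought to bear on the present problem in \cite{KK}. Lemma \ref{high} adapts the additional regularity argument for self-similar solutions in \cite{KTV}. The use of a modified energy that is small compared with its kinetic part comes from \cite{CRSW}, which builds on \cite{CKSTT}.
\end{remark}

For $0<s<1$, H\"older's and Sobolev's inequalities give $\|f\|_{L^2(\mathcal B)}\lesssim\varrho^s\|f\|_{H^s}$. With \eqref{ball} and Theorem \ref{main}, this improves the scaling lower bound $\|u(t)\|_{H^s}\gtrsim(T^*-t)^{-s/2}$ of \cite{CW} along a sequence.

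\begin{corollary}
If $0<s\le1$, every blowup solution with $u_0\in H^s$ satisfies $\limsup_{t\uparrow T^*}\ell(t)^s\|u(t)\|_{H^s}>0$.
\end{corollary}

\section{Mass concentration}\label{sec:conc}

We write $F(u)=|u|^2u$. The symbol $\|\cdot\|_q$ denotes the norm of $L^q(\R^2)$ and, for a time interval $I$, $\|\cdot\|_{L^q(I)}$ denotes that of $L^q(I\times\R^2)$. The first of our two key statements does not involve the ground state.

\begin{proposition}\label{key}
For every $A\ge1$ there is $\Gamma=\Gamma(A)$ such that every $L^2$ blowup solution satisfies
\[
\limsup_{t\uparrow T^*}\|u\|^4_{L^4([t,\,t+\Gamma\ell(t)^2])}\ge A .
\]
\end{proposition}

It rests on a statement about approximate solutions. Call a function $U$ on $I\times\R^2$ \emph{regular} if it is absolutely continuous in time with values in $H^k$ for every $k$. Its \emph{residual} is
\[
\res(U)=iU_t+\Delta U+F(U).
\]

\begin{proposition}\label{rigid}
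There is an absolute constant $a>0$ with the following property. If $M\ge1$ and $B\ge B_0(M)$, then no regular function $U$ on $[-4^B,-1]\times\R^2$ satisfies all of the following:
\begin{enumerate}
\item[(i)] $\|U(t)\|_2^2\le M$ for all $t$;
\item[(ii)] $\|\nabla U(t)\|_2^2\le a\,|t|^{-1}\log B$ for all $t$;
\item[(iii)] $\|\res(U)\|_{L^1_tL^2_x}\le1/B$;
\item[(iv)] $\|U(-1)\|_4^4\ge\max\{\|\nabla U(-1)\|_2^2,\,1/M\}$.
\end{enumerate}
\end{proposition}

To pass from Proposition \ref{key} to mass concentration we use a compactness argument of the kind found in \cite{K,KTV}. It needs two known results.

The first is Dodson's theorem \cite{D}, in the uniform form that follows from \cite{TVZ} and the small data theory. If $m_*<M[Q]$, every solution $v$ with $M[v]\le m_*$ is global and
\begin{equation}\label{dodson}
\|v\|_{L^4(\R)}^4\le C(m_*)M[v].
\end{equation}

The second is the nonlinear profile decomposition \cite{K}, which is based on \cite{MV}. Let $u_n$ be solutions with $M[u_n]\le M$ that are bounded in $L^4([0,1])$. Along a subsequence, there are solutions $v^j$ with $\sum_jM[v^j]\le M$ and symmetries $\mathcal G^j_n$ with the properties below. Each $\mathcal G_n^j$ is composed of a space-time translation, a Galilean boost, and a dilation that multiplies lengths by $\lambda^j_n$.
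\begin{enumerate}
\item[(P1)] The time intervals $I^j_n$ that $\mathcal G^j_n$ carries onto $[0,1]$ lie in a fixed interval on which $v^j$ has finite $L^4$ norm.
\item[(P2)] If $j\ne k$ and $f,g\in L^4(\R\times\R^2)$, then $\|(\mathcal G^j_nf)(\mathcal G^k_ng)\|_{L^2(\R)}\to0$.
\item[(P3)] $\lim_{J\to\infty}\limsup_{n\to\infty}\|u_n-\sum_{j\le J}\mathcal G^j_nv^j\|_{L^4([0,1])}=0$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{key}]
We may assume $m_*:=M[Q]-\ep>0$. Put $A=C(m_*)M+1$.

\smallskip\noindent{\bf a. Little local mass implies a space-time bound.}
We claim that there is $r_0=r_0(M,\ep)$ such that, for every solution of mass at most $M$ on a compact interval $I$,
\begin{equation}\label{claim}
\sup_{t\in I,\ y\in\R^2}\int_{|x-y|<r_0|I|^{1/2}}|u(t)|^2\le m_*\quad\Longrightarrow\quad\|u\|_{L^4(I)}^4<A .
\end{equation}
Suppose not. Shortening the intervals and rescaling, we find solutions $u_n$ with $\|u_n\|^4_{L^4([0,1])}=A$ that have mass at most $m_*$ in every ball of radius $n$, at every time in $[0,1]$. Take their profile decomposition. We may assume that the endpoints of each $I_n^j$ converge in $[-\infty,\infty]$.

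If the two limits coincide, then $\|v^j\|_{L^4(I^j_n)}\to0$ by (P1). Otherwise $|I^j_n|=(\lambda^j_n)^{-2}$ is bounded below, so $\lambda_n^j$ is bounded above. By (P2) and (P3), $(\mathcal G^j_n)^{-1}u_n\rightharpoonup v^j$ in $L^4(I')$ for some nondegenerate interval $I'$. These functions have mass at most $m_*$ in every ball of radius $n/\lambda_n^j\to\infty$. Weak lower semicontinuity and conservation of mass give $M[v^j]\le m_*$, so \eqref{dodson} applies to $v^j$. Using (P2) and (P3) again,
\[
A\le\sum_j\limsup_n\|v^j\|_{L^4(I^j_n)}^4\le C(m_*)M,
\]
which is false. This proves \eqref{claim}.

\smallskip\noindent{\bf b. The log-log window.}
Let $\Gamma=\Gamma(A+1)$ and $r=2r_0\Gamma^{1/2}$. For $t$ near $T^*$ we have $\ell\ge\ell(t)/2$ on $I=[t,t+\Gamma\ell(t)^2]$. If \eqref{quant} failed, \eqref{claim} would give $\|u\|_{L^4(I)}^4<A$ for all such $t$, contrary to Proposition \ref{key}. Letting $\ep\to0$ gives \eqref{gammaform}.

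\smallskip\noindent{\bf c. Radial data.}
A ball of radius $\varrho$ centered at $y$ has at least $c|y|/\varrho$ disjoint rotated copies. If a radial function of mass at most $M$ has mass at least $m_*/2$ in this ball, then $|y|\lesssim\varrho M/m_*$. So we may take $y=0$ after enlarging $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{H1thm}, assuming Proposition \ref{rigid}]
Let $c_0^2=a/2$, and suppose that the conclusion fails for some very small $\tau$. Put $B=\lfloor\log_4(1/\tau)\rfloor$ and
\[
v(t,x)=\tau u(T^*+\tau^2t,\tau x),\qquad -4^B\le t\le-1 .
\]
Since $\log|\log\tau^2|\le2\log B$, the solution $v$ satisfies (ii). The scaling lower bound gives $\|\nabla v(-1)\|_2\ge c(u)>0$, and $E[v]=\tau^2E[u_0]$ is small. Hence $\|v(-1)\|_4^4\ge\frac32\|\nabla v(-1)\|_2^2$.

Let $U=P_{\le K}v$, with the Littlewood--Paley projection of Section \ref{sec:local}. This function is regular. As $K\to\infty$, we have $U\to v$ in $C_tH^1_x$ and $\res(U)=F(U)-P_{\le K}F(v)\to0$ in $C_tL^2_x$. For large $K$, conditions (i)--(iv) hold with $M$ independent of $\tau$. This contradicts Proposition \ref{rigid}.
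\end{proof}

\section{Local-in-time theory}\label{sec:local}

Here we assume that Proposition \ref{key} fails, and construct a regular function that stays close to $u$ over many dyadic time scales.

By scaling we take $T^*=1$. This changes $\ell$ by a factor $1+o(1)$, which can be absorbed by doubling $\Gamma$. So we assume that, for given $A\ge1$ and $\Gamma>0$,
\begin{equation}\label{hyp}
\|u\|^4_{L^4([t,\,t+\Gamma\ell(t)^2])}\le A\qquad\text{for all $t$ near $1$}.
\end{equation}
Put $t_n=1-4^{-n}$ and $I_n=[t_n,t_{n+1}]$ for $n\ge0$. Let $N$ be a large integer and let $\delta=10^{-3}$. In this section and in Section \ref{sec:last}, implicit constants may depend on $u$, $A$ and $\Gamma$, but not on $N$ or $n$. The letter $C$ denotes absolute constants.

For $0\le n\le N$ we have
\begin{equation}\label{steps}
\|u\|_{L^4(J)}^4\le A\qquad\text{if }J\subset I_n\text{ and }|J|\le\frac{\Gamma4^{-n}}{8\log N}.
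\end{equation}
For $n$ beyond a fixed index this follows from \eqref{hyp}. For the remaining $n$ it holds because $N$ is large. In particular,
\begin{equation}\label{logN}
\|u\|_{L^4(I_n)}^4\lesssim\log N,\qquad0\le n\le N .
\end{equation}

\subsection{Strichartz estimates}
Let $P_{\le K}$, $K>0$, have the symbol $\varphi(\xi/K)$, where $0\le\varphi\le1$ is smooth, equals $1$ for $|\xi|\le1$, and vanishes for $|\xi|\ge2$. Put $P_{>K}=1-P_{\le K}$, $u_{\le K}=P_{\le K}u$ and $u_{>K}=P_{>K}u$. On an interval $I$ with left endpoint $t'$, set
\[
\|v\|_{S(I)}=\|v(t')\|_2+\|(i\partial_t+\Delta)v\|_{L^{4/3}(I)} .
\]
The Strichartz inequality bounds $\sup_I\|v(t)\|_2+\|v\|_{L^4(I)}$ by $C\|v\|_{S(I)}$. We also use Bourgain's bilinear estimate \cite{B} in the form given in \cite{KTV,KV}: for $K\ge4\Lambda$,
\begin{equation}\label{bilinear}
\|v_{>K}\,w_{\le\Lambda}\|_{L^2(I)}\le C(\Lambda/K)^{1/2}\|v_{>K}\|_{S(I)}\|w_{\le\Lambda}\|_{S(I)} .
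\end{equation}
For $k\le n$,
\begin{equation}\label{decay}
\Big\|\int_{I_k\cap[0,t]}e^{i(t-s)\Delta}H(s)\,ds\Big\|_{L^4(I_n)}\le C2^{-(n-k)/2}\|H\|_{L^{4/3}(I_k)} .
\end{equation}
For $k\ge n-1$ this is the Strichartz inequality. For $k\le n-2$ it follows from $\|e^{it\Delta}\|_{L^{4/3}\to L^4}\le C|t|^{-1/2}$ and H\"older's inequality in time.

The free evolution of the data enters through
\[
d_n=\|e^{it\Delta}u_0\|_{L^4(I_n)},\qquad b_n=\sum_{k\le n}2^{-(n-k)/8}d_k^{1/2}.
\]
We have $(d_n)\in\ell^4$, hence $(b_n)\in\ell^8$. Also $d_n\lesssim d_n^{1/2}\le b_n$, and $b_k\le2^{(n-k)/8}b_n$ for $k\le n$.

\subsection{Control of high frequencies}

\begin{lemma}\label{high}
There is an absolute constant $\eta>0$ such that the following holds for large $N$. Let $\tau\le t_{N+1}$ and $I_n^\tau=I_n\cap[0,\tau]$. Suppose that $\|u_{>\Lambda}\|_{L^4(I_n^\tau)}\le2\eta$ for all $n$. Then, for all $n$ and all $K\ge N^\delta\Lambda$,
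\[
\|u_{>K}\|_{L^4(I_n^\tau)}+\|P_{>K}F(u)\|_{L^{4/3}(I_n^\tau)}\lesssim b_n+N^{-1}.
\]
The constant is independent of $\tau$ and $\Lambda$.
\end{lemma}

\begin{proof}
All norms are taken on $I_n^\tau$. Let $K\ge N^{\delta/2}\Lambda$, and put
\[
f_n(K)=\|P_{>K}F(u)\|_{L^{4/3}},\qquad g_n(K)=\sum_{k\le n}2^{-(n-k)/4}f_k(K).
\]
By Duhamel's formula, $u_{>K}=e^{it\Delta}P_{>K}u_0+\sum_{k\le n}v_k$, where $v_k$ is the contribution of $P_{>K}F(u)$ on $I_k$. By \eqref{decay},
\begin{equation}\label{uK}
\|u_{>K}\|_{L^4}\le C\big(d_n+g_n(K)\big).
\end{equation}

The product $v_ku_{\le\Lambda}$ has two bounds in $L^2$. H\"older's inequality, \eqref{logN} and \eqref{decay} bound it by a multiple of $2^{-(n-k)/2}f_k(K)(\log N)^{1/4}$. Estimate \eqref{bilinear} bounds it by a multiple of $(\Lambda/K)^{1/2}f_k(K)(\log N)^{3/4}$. Take the geometric mean, and treat the free wave in the same way. This gives
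\begin{equation}\label{prod}
\|u_{>K}u_{\le\Lambda}\|_{L^2}\lesssim N^{-\delta/8}(\log N)^{1/2}\big(d_n^{1/2}+g_n(K)\big).
\end{equation}

Now $P_{>8K}F(u_{\le K})=0$, and
\[
|F(u)-F(u_{\le K})|\le C|u_{>K}|\big(|u_{>K}|^2+|u_{>\Lambda}|^2+|u_{\le\Lambda}|^2\big).
\]
Since $u_{>K}=P_{>K}u_{>\Lambda}$ has $L^4$ norm at most $C\eta$, we obtain
\[
f_n(8K)\le C\eta^2\|u_{>K}\|_{L^4}+C\|u\|_{L^4}\|u_{>K}u_{\le\Lambda}\|_{L^2}.
\]
For large $N$, \eqref{logN}, \eqref{uK} and \eqref{prod} therefore yield
\[
f_n(8K)\le C_ub_n+C\eta^2g_n(K),
\]
with $C_u$ depending only on $u$.

Choose $\eta$ so that $C\eta^2\sum_{j\ge0}2^{-j/8}\le\theta:=8^{-4/\delta}$. If $f_n(K)\le2C_ub_n+Y$ for all $n$, it follows that $f_n(8K)\le2C_ub_n+\theta Y$ for all $n$. By \eqref{logN} we can start with $Y\lesssim\log N$. To reach a frequency $K\ge N^\delta\Lambda$ we may iterate $j=\lfloor\frac\delta2\log_8N\rfloor$ times, and $\theta^j\lesssim N^{-2}$. This proves the bound on $f_n(K)$. The other bound follows from \eqref{uK}.
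\end{proof}

Define the \emph{frequency front} $\Lambda_n$ as the least $\Lambda\ge2^n$ such that
\[
\|u_{>K}\|_{L^4(I_k)}\le\eta\qquad\text{for all }K\ge\Lambda\text{ and }k\le n .
\]
It is finite, nondecreasing in $n$, and independent of $N$. We begin with a crude limit on its growth.

\begin{lemma}\label{speed}
For $1\le n\le N$ we have $\log(\Lambda_n/\Lambda_{n-1})\lesssim(\log N)^2$.
\end{lemma}

\begin{proof}
Since $b_n\to0$, we may discard finitely many $n$ and assume that the bound in Lemma \ref{high} is at most $\eta$ on $I_n^\tau$. By \eqref{logN}, we can cut $I_n$ into $O(\log N)$ intervals on each of which $\sup_K\|u_{>K}\|_{L^4}\le\eta$.

Let $\tau<\tau'$ be consecutive cut points. Suppose that $\Lambda\ge\Lambda_{n-1}$ and that $\|u_{>K}\|_{L^4(I_n^\tau)}\le\eta$ for all $K\ge\Lambda$. The hypothesis of Lemma \ref{high} then holds up to time $\tau'$. So $\|u_{>K}\|_{L^4(I_n^{\tau'})}\le\eta$ for all $K\ge N^\delta\Lambda$. Starting from $\tau=t_n$ and $\Lambda=\Lambda_{n-1}$, we cross $I_n$ after $O(\log N)$ such steps.
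\end{proof}

\subsection{Almost conservation of a modified energy}
Let $B=\lfloor N^\delta\rfloor$. A \emph{block} is a set $\{n_0,\dots,n_0+B\}\subset\{0,\dots,N\}$. It is \emph{good} if $b_n\le N^{-1/16}$ for all of its elements.

Given a good block, put $K_n=N^\delta\Lambda_n$, and define $U$ on $[t_{n_0},t_{n_0+B+1}]$ by
\begin{equation}\label{Udef}
U(t_{n_0})=P_{\le K_{n_0}}u(t_{n_0}),\qquad(i\partial_t+\Delta)U=-P_{\le K_n}F(u)\quad\text{on }I_n .
\end{equation}
On $I_n$ the Fourier support of $U$ lies in $\{|\xi|\le2K_n\}$. By Bernstein's inequality, $U$ is regular.

\begin{proposition}\label{ac}
For $n$ in a good block and $t\in I_n$, we have $\|U(t)\|_2\lesssim1$ and
\begin{gather}
\|u-U\|_{L^4(I_n)}+\|\res(U)\|_{L^{4/3}(I_n)}\lesssim N^{-1/20},\label{close}\\
|E[U(t)]|\lesssim K_{n_0}^2+N^{-1/20}K_n^2,\label{energy}\\
\|\nabla U(t)\|_2\le C_A\Big(\frac{\log N}{\Gamma}\Big)^{1/2}2^n+O\big(K_{n_0}+N^{-1/40}K_n\big),\label{grad}\\
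\Lambda_n\le N^{2\delta}\max\{2^n,\Lambda_{n_0}\}.\label{front}
\end{gather}
The constant $C_A$ depends only on $A$.
\end{proposition}

\begin{proof}
On $I_n$,
\[
u-U=e^{it\Delta}P_{>K_{n_0}}u_0+i\sum_{k\le n}\int_{I_k\cap[0,t]}e^{i(t-s)\Delta}P_{>K_{\max(k,n_0)}}F(u(s))\,ds .
\]
By Lemma \ref{high}, the $k$th source term is $O(b_k+N^{-1})$ in $L^{4/3}(I_k)$. Thus \eqref{decay} gives
\[
\|u-U\|_{L^4(I_n)}\lesssim b_n+N^{-1}\lesssim N^{-1/16}.
\]
The Strichartz inequality, applied to $u-U$ from time $t_{n_0}$, gives $\|U(t)\|_2\lesssim1+BN^{-1/16}\lesssim1$. Since $\res(U)=F(U)-F(u)+P_{>K_n}F(u)$, we obtain
\[
\|\res(U)\|_{L^{4/3}(I_n)}\lesssim(\log N)^{1/2}N^{-1/16}.
\]
This proves \eqref{close}.

Next, $|E[U(t_{n_0})]|\lesssim K_{n_0}^2$. By Bernstein's inequality, on $I_k$,
\[
\Big|\frac{d}{dt}E[U]\Big|\le\|\Delta U+F(U)\|_4\|\res(U)\|_{4/3}\lesssim K_k^2\|U\|_4\|\res(U)\|_{4/3}.
\]
The total change up to time $t$ is therefore $O(B(\log N)N^{-1/16}K_n^2)$, which proves \eqref{energy}.

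Cut $I_n$ into equal intervals $J$ whose length lies between $\Gamma4^{-n}/(16\log N)$ and twice that number. By \eqref{steps} and \eqref{close}, $\|U\|_{L^4(J)}^4\le2A$. Hence at some time $t'\in J$,
\[
\|\nabla U(t')\|_2^2=\tfrac12\|U(t')\|_4^4+2E[U(t')]\le A/|J|+2|E[U(t')]| .
\]
Apply the Strichartz inequality to $(i\partial_t+\Delta)\nabla U=-\nabla F(U)+\nabla\res(U)$ on at most $CA$ subintervals of $J$ where $U$ is small in $L^4$. This gives
\[
\sup_J\|\nabla U(t)\|_2+\|\nabla U\|_{L^4(J)}\le C_A\big(\|\nabla U(t')\|_2+\|\nabla\res(U)\|_{L^{4/3}(J)}\big).
\]
The last norm is $O(N^{-1/20}K_n)$, because $\res(U)$ has frequencies at most $6K_n$. This proves \eqref{grad}.

Summing the $L^4$ bound over $J$ and using \eqref{close}, we find for $n_0\le k\le n$ and any $K$ that
\[
\|u_{>K}\|_{L^4(I_k)}\lesssim N^{-1/20}+K^{-1}(\log N)\big(2^n+K_{n_0}+N^{-1/40}K_n\big).
\]
By the definition of $\Lambda_n$, it follows that
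\[
\Lambda_n\lesssim(\log N)\big(2^n+N^\delta\Lambda_{n_0}+N^{\delta-1/40}\Lambda_n\big).
\]
The last term can be absorbed, and \eqref{front} follows.
\end{proof}

\section{A slowly collapsing core must shed mass}\label{sec:convex}

We now prove Proposition \ref{rigid}. This section is independent of the previous one.

\subsection{A convexity inequality}
Let $w$ be regular, supported in $\{|x|\le\varrho_0\}$, and of constant mass $\mu\in[1/M,M]$. Write $f=\res(w)$. Define the following functions of $(t,x_1)$:
\[
\rho=\int|w|^2dx_2,\qquad j=2\im\int\bar w\,\partial_1w\,dx_2,\qquad m=\int_{x_1}^\infty\rho(t,y)\,dy .
\]
For a large parameter $L$, put $\al=1/L$, $\ep=e^{-L}$, and
\[
G(m)=(m+\ep)^\al-\ep^\al-\frac m\mu\big((\mu+\ep)^\al-\ep^\al\big),\qquad0\le m\le\mu .
\]
Then $G$ is concave, $G(0)=G(\mu)=0$, $|G'|\le e^L$ and $|G''|\le e^{2L}$. Set
\[
R(t)=\int G(m)\,dx_1>0,\qquad W(t)=\int G'(m)\,j\,dx_1 .
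\]

\begin{lemma}\label{convex}
If $L\ge L_0(M)$, then for almost every $t$,
\begin{align}
|\dot R-W|&\le4\varrho_0e^L\|\im(\bar wf)\|_1,\label{first}\\
\dot W&\ge c_1\frac{L^2}{R^3}-\frac{C_1}{L}\|\nabla w\|_2^3-C_Me^{2L}\|\nabla w\|_2\|f\|_2 .\label{second}
\end{align}
The constants $c_1,C_1>0$ are absolute.
\end{lemma}

\begin{proof}
Subscripts $x$ denote derivatives in $x_1$, and unmarked integrals are taken in $x_1$. Put $\sigma=\|\nabla w\|_2$ and
\[
k_i=\int|\partial_iw|^2dx_2,\qquad\nu=\int|w|^4dx_2,\qquad\Pi=4k_1-\rho_{xx}-\nu .
\]

\smallskip\noindent{\bf a. Conservation laws.}
After integration in $x_2$, the local laws for mass and momentum read
\[
m_t=j+h,\qquad j_t+\Pi_x=4\re\int\bar f\,\partial_1w\,dx_2-2\partial_1\re\int\bar wf\,dx_2 ,
\]
where $h(t,x_1)=2\int_{\{y_1>x_1\}}\im(\bar wf)(t,y)\,dy$. Since the mass is constant, $h$ vanishes for $|x_1|>\varrho_0$. This gives \eqref{first}.

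Differentiating $W$ and integrating by parts, with $m_x=-\rho$, we get
\[
\dot W=\int(-G''(m))(\rho\Pi-j^2)+O_M\big(e^{2L}\sigma\|f\|_2\big).
\]
To bound the error we used $\|h\|_\infty\le2\sqrt\mu\|f\|_2$, $\|j\|_1\le2\sqrt\mu\,\sigma$, and the case $m\le\mu$ of
\begin{equation}\label{rhobound}
\rho=-\int_{x_1}^\infty\rho_x\le2\sqrt m\,\sigma .
\end{equation}
The Cauchy--Schwarz inequality in $x_2$ gives $\rho_x^2+j^2\le4\rho k_1$. With $q=m+\ep$, the main term of $\dot W$ is therefore at least
\begin{equation}\label{mainterm}
\al(1-\al)\int q^{\al-2}\big(\rho_x^2-\rho\rho_{xx}-\rho\nu\big).
\end{equation}
For large $L$ we have $e^{-1}\le q^\al\le2$.

\smallskip\noindent{\bf b. The dispersive term.}
Let $p=\rho/q=-(\log q)_x$. This function is nonnegative, smooth and compactly supported. From $\rho_x=q(p_x-p^2)$ and $\rho_{xx}=q(p_{xx}-3pp_x+p^3)$ we find
\[
\rho_x^2-\rho\rho_{xx}=q^2\big(p_x^2-pp_{xx}+p^2p_x\big).
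\]
Since $(q^\al)_x=-\al q^\al p$, integration by parts gives
\[
-\int q^\al pp_{xx}=\int q^\al(p_x^2-\al p^2p_x),\qquad\int q^\al p^2p_x=\frac\al3\int q^\al p^4 .
\]
We arrive at the identity
\begin{equation}\label{identity}
\int q^{\al-2}(\rho_x^2-\rho\rho_{xx})=2\int q^\al p_x^2+\frac{\al(1-\al)}3\int q^\al p^4 .
\end{equation}

\smallskip\noindent{\bf c. The nonlinear term.}
Let $X=\int p_x^2$. We claim that
\begin{equation}\label{p4}
\int p^4\rho\le C(\sigma^4+X^{4/3}).
\end{equation}
If $\mu>1$, choose $x_0$ with $m(x_0)=1$. Otherwise take $x_0=-\varrho_0$, where $p=0$. By \eqref{rhobound}, $p\le2\sigma/\sqrt m$ wherever $m>0$. So $p(x_0)\le2\sigma$, and the region $x_1<x_0$ contributes at most $16\sigma^4\int_1^\infty m^{-2}dm$ to \eqref{p4}.

For $x_1>x_0$ we have $\int_{x_0}^{x_1}p=\log(q(x_0)/q(x_1))\le\log(2/q(x_1))$. Integrating $(p^{3/2})_x$ and using Cauchy--Schwarz, we get
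\[
p^{3/2}\le(2\sigma)^{3/2}+\tfrac32X^{1/2}\big(\log(2/q)\big)^{1/2}.
\]
As $\rho\,dx_1=-dq$ and $\int_0^2(\log(2/q))^{4/3}dq<\infty$, this proves \eqref{p4}.

The one-dimensional inequality $\sup_{x_2}|w|^2\le\rho^{1/2}k_2^{1/2}$ gives $\nu\le\rho^{3/2}k_2^{1/2}$. By \eqref{p4} and Young's inequality,
\[
\int q^{\al-2}\rho\nu\le2\int p^2\rho^{1/2}k_2^{1/2}\le C\sigma(\sigma^2+X^{2/3})\le\tfrac12X+C\sigma^3 .
\]
The first term on the right of \eqref{identity} absorbs $\frac12X$. Hence \eqref{mainterm} is at least $cL^{-2}\int p^4-CL^{-1}\sigma^3$.

\smallskip\noindent{\bf d. The width of the tail.}
Let $Z$ be the interval on which $\ep^{1/2}\le q\le\ep^{1/4}$. Then $\int_Zp=L/4$. On $Z$, for large $L$,
\[
G(m)\ge e^{-1/2}-e^{-1}-2M\ep^{1/4}\ge\tfrac15 .
\]
Thus $|Z|\le5R$, and H\"older's inequality gives $\int p^4\ge(L/4)^4(5R)^{-3}$. This proves \eqref{second}.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
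Let $a\le1/100$ be a constant to be chosen, and suppose that $U$ satisfies (i)--(iv). Put $D=B^{1/100}$ and $L=\log D$, so that
\[
\|\nabla U(t)\|_2^2\le100aL/|t|\le L/|t| .
\]
Implicit constants may depend on $M$, and $o(1)$ refers to $B\to\infty$.

\smallskip\noindent{\bf a. An almost empty annulus.}
Summing the Gagliardo--Nirenberg inequality over unit squares $\square$ gives
\[
\|g\|_4^4\le C\sup_\square\|g\|_{L^2(\square)}^2\big(\|\nabla g\|_2^2+\|g\|_2^2\big).
\]
By (i) and (iv), after a translation, $U(-1)$ has mass at least $\mu_0=\mu_0(M)>0$ in the unit disc.

There are at least $cB/\log B$ disjoint annuli $\{s/B\le|x|<Bs\}$ with $B^3\le s\le2^BB^{-3}$. In one of them, $U(-1)$ has mass at most $B^{-2/3}$. Replace $U$ by $sU(s^2t,sx)$, which preserves (i)--(iii). The new time interval contains
\[
\mathcal I=[-D^6,-D^{-6}].
\]
At its final time $t_f=-s^{-2}$, there is still mass at least $\mu_0$ in the unit disc, and
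\[
\|U(t_f)\|_{L^2(1/B\le|x|\le B)}\le B^{-1/3}.
\]

For any Lipschitz function $0\le\psi\le1$, the local conservation of mass gives
\[
\Big|\frac d{dt}\|\psi U\|_2\Big|\le2\|\nabla\psi\|_\infty\|\nabla U\|_2+\|\res(U)\|_2 .
\]
Consequently,
\begin{equation}\label{transport}
\big|\|\psi U(t)\|_2-\|\psi U(t_f)\|_2\big|\le4\|\nabla\psi\|_\infty(L|t|)^{1/2}+1/B .
\end{equation}
Let $r=D^{32}$. For $2/B\le\varrho\le2r$, choose $\psi$ equal to $1$ on $\{\varrho\le|x|\le2r\}$ and supported in $\{\varrho/2\le|x|\le4r\}$, with $|\nabla\psi|\lesssim1/\varrho$. We obtain
\begin{equation}\label{tail}
\|U(t)\|_{L^2(\varrho\le|x|\le2r)}\lesssim\frac{(L|t|)^{1/2}}\varrho+B^{-1/3}.
\end{equation}
In particular, on $\mathcal I$, the norm of $U(t)$ in $L^2(\Omega)$ is $O(D^{-28})$, where $\Omega=\{r\le|x|\le2r\}$.

\smallskip\noindent{\bf b. Isolating the core.}
Let $\chi(x)=\varphi(x/r)$, where $0\le\varphi\le1$ is smooth, equals $1$ on the unit disc, and vanishes for $|x|\ge2$. For $V=\chi U$,
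\[
\res(V)=\chi\res(U)+\big(2\nabla\chi\cdot\nabla U+U\Delta\chi\big)+(\chi^3-\chi)F(U).
\]
The middle term is supported in $\Omega$ and is $O(D^{-28})$ in $L^1_{\mathcal I}L^2_x$. The last term does not contribute to $\im(\bar V\res(V))$. Its $L^2_x$ norm is at most
\[
\|U\|_{L^6(\Omega)}^3\le\|U\|_{L^2(\Omega)}^{1/2}\|U\|_{10}^{5/2}\lesssim D^{-14}\|\nabla U\|_2^2 .
\]
Since $\int_{\mathcal I}\|\nabla U\|_2^2\,dt\lesssim L^2$, we conclude that
\begin{equation}\label{Verr}
\|\res(V)\|_{L^1_{\mathcal I}L^2_x}\lesssim L^2D^{-14},\qquad\|\im(\bar V\res(V))\|_{L^1(\mathcal I)}\lesssim D^{-56}.
\end{equation}

By \eqref{transport}, $\mu:=\|V(-D^{-6})\|_2^2\ge\mu_0/2$. Put $\beta(t)=\sqrt\mu/\|V(t)\|_2$ and $w=\beta V$, so that $w$ has constant mass $\mu$. The second bound in \eqref{Verr} gives $\sup_{\mathcal I}|\beta-1|+\int_{\mathcal I}|\dot\beta|\lesssim D^{-56}$. Moreover,
\[
\res(w)=\beta\res(V)+i\dot\beta V+(\beta^3-\beta)F(V),\qquad\|F(V)\|_{L^1_{\mathcal I}L^2_x}\lesssim L^2 .
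\]
So \eqref{Verr} holds with $w$ in place of $V$. For large $B$ we also have
\begin{equation}\label{wgrad}
\|\nabla w(t)\|_2\le20(aL/|t|)^{1/2}\qquad\text{on }\mathcal I.
\end{equation}

Apply Lemma \ref{convex} to $w$, with $\varrho_0=2r$ and with $M$ enlarged if necessary. Since $G(m)\le D\min\{m,\mu-m\}$, estimate \eqref{tail} gives, on $\mathcal I$,
\begin{equation}\label{crude}
R(t)\le D\int|x||w|^2dx\lesssim D\int_0^{2r}\min\Big\{1,\frac{L|t|}{\varrho^2}+B^{-2/3}\Big\}d\varrho\lesssim D^2|t|^{1/2}.
\end{equation}

\smallskip\noindent{\bf c. Convexity.}
Let $e_1=\dot R-W$, and let $e_2=C_Me^{2L}\|\nabla w\|_2\|\res(w)\|_2$ be the error in \eqref{second}. By \eqref{first}, \eqref{Verr} and \eqref{wgrad},
\[
\int_{\mathcal I}|e_1|\lesssim D^{32+1-56}=o(1),\qquad D^6\int_{\mathcal I}e_2\lesssim L^3D^{6+2+3-14}=o(1).
\]
Put $\kappa=8000\,C_1a^{3/2}$, so that $C_1L^{-1}\|\nabla w\|_2^3\le\kappa L^{1/2}|t|^{-3/2}$. Define
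\[
Y(t)=R(t)-4\kappa(L|t|)^{1/2}-\int_{-D^6}^te_1(t')\,dt'+\int_{-D^6}^t(t-t')e_2(t')\,dt' .
\]
Then $\dot Y$ is absolutely continuous, and \eqref{second} shows that, on $\mathcal I$,
\[
\ddot Y\ge c_1L^2/R^3>0,\qquad Y=R-4\kappa(L|t|)^{1/2}+o(1).
\]
By \eqref{crude}, $Y(-D^6)\le O(D^5)$ and $Y(-D^{-6})\le o(1)$. Convexity gives $Y\le o(1)$ on $[-3,-1]$. Hence $R\le7\kappa\sqrt L$ on that interval. Since $R>0$, we also have $Y(-2)\ge-4\kappa\sqrt{2L}-o(1)$. Therefore
\[
\frac{c_1L^2}{(7\kappa\sqrt L)^3}\le\int_{-3}^{-1}(1-|t+2|)\ddot Y\,dt=Y(-3)-2Y(-2)+Y(-1)\le12\kappa\sqrt L .
\]
This says that $12\cdot7^3\kappa^4\ge c_1$, which is false if the absolute constant $a$ is small enough. \qed

\section{The modified kinetic energy reaches the log-log rate}\label{sec:last}

\begin{proof}[Proof of Proposition \ref{key}]
We return to the setting of Section \ref{sec:local}. We assume \eqref{hyp} with $\Gamma=8C_A^2/(a\delta)$, where $C_A$ is the constant in \eqref{grad}, and derive a contradiction for large $N$.

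\smallskip\noindent{\bf a. Choice of a block.}
Consider the blocks starting at $n_0=iB$, for $0\le i<\lfloor N/B\rfloor$. Since $(b_n)\in\ell^8$, only $O(N^{1/2})$ of them fail to be good. Let
\[
z_i=\log_2\Lambda_{iB}-iB\ge0 .
\]
Lemma \ref{speed} gives $z_{i+1}\le z_i+O(B\log^2N)$ for every $i$. If the $i$th block is good and $z_i>B/4$, then \eqref{front} gives
\[
z_{i+1}\le\max\{0,z_i-B\}+2\delta\log_2N\le z_i-B/8 .
\]
If this applied to every good block, summation would give
\[
0\le z_0+O(N^{1/2}B\log^2N)-N/16,
\]
which is false. So some good block has $\Lambda_{n_0}\le2^{n_0+B/4}$.

Fix this block and the function $U$ of \eqref{Udef}. For $n_0+B/2\le n\le n_0+B$, we have $K_{n_0}\le N^\delta2^{-B/4}2^n$, and \eqref{front} gives $K_n\le N^{3\delta}2^n$. Proposition \ref{ac} now shows that, for these $n$ and $t\in I_n$,
\begin{equation}\label{final1}
|E[U(t)]|=o(4^n),\qquad\|\nabla U(t)\|_2^2\le\frac{4C_A^2\log N}{\Gamma(1-t)} .
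\end{equation}
By the inequalities of H\"older and Bernstein, and \eqref{close},
\begin{equation}\label{final2}
\|\res(U)\|_{L^1_{I_n}L^2_x}\lesssim|I_n|^{1/4}K_n^{1/2}N^{-1/20}\lesssim N^{2\delta-1/20}.
\end{equation}

\smallskip\noindent{\bf b. The modified solution is not small.}
Let $a_n=\|u\|_{L^4(I_n)}$. Duhamel's formula and \eqref{decay} give, for every $n\ge0$,
\begin{equation}\label{rec}
a_n\le d_n+C_2\sum_{k\le n}2^{-(n-k)/2}a_k^3 ,
\end{equation}
with $C_2$ absolute. The same inequality holds when $I_n$ is replaced by an initial subinterval. Fix $\eta_1>0$ with $C_2\eta_1^2\le1/100$.

We claim that $a_n\ge\eta_1$ for some $n\in[n_0+3B/4,n_0+B]$. Suppose not. For $n>n_0+B$, the term $d_n$ is $o(1)$ as $N\to\infty$. By \eqref{logN}, the terms with $k<n_0+3B/4$ contribute $O(2^{-B/8}\log N)=o(1)$ to \eqref{rec}. Induction on $n$, with a continuity argument inside each $I_n$, then gives $a_n\le\eta_1$ for all $n>n_0+B$.

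Thus $C_2a_k^3\le a_k/100$ for all but finitely many $k$. Apply Young's inequality to \eqref{rec} on finite ranges of $n$. Since $(d_n)\in\ell^4$, we get $(a_n)\in\ell^4$. This contradicts blowup and proves the claim.

For this $n$, \eqref{close} provides a time $t'\in I_n$ with $\|U(t')\|_4^4\ge(\eta_1/2)^44^n$. By the energy bound in \eqref{final1}, we also have $\|\nabla U(t')\|_2^2\le\|U(t')\|_4^4$.

\smallskip\noindent{\bf c. Rescaling.}
Let $\lambda=(1-t')^{1/2}$, $B'=\lfloor B/4\rfloor$, and
\[
\widetilde U(t,x)=\lambda U(1+\lambda^2t,\lambda x),\qquad-4^{B'}\le t\le-1 .
\]
Only the intervals $I_k$ with $n_0+B/2\le k\le n$ are involved. We check the conditions of Proposition \ref{rigid} for $\widetilde U$, with $B'$ in place of $B$.

Conditions (i) and (iv) hold with $M$ independent of $N$, by Proposition \ref{ac} and Step b. Since $\log N\le(2/\delta)\log B'$, condition (ii) follows from \eqref{final1} and the choice of $\Gamma$. Finally, \eqref{final2} gives
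\[
\|\res(\widetilde U)\|_{L^1_tL^2_x}\lesssim N^{3\delta-1/20}=o(1/B'),
\]
which is (iii). For large $N$ this contradicts Proposition \ref{rigid}.
\end{proof}

\end{document}
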